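\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\TT}{\mathsf{T}}
\newcommand{\UU}{\mathsf{U}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\hH}{\widehat{H}}

\begin{document}

\title{Golod--Shafarevich quotients and virtual cohomology\\ of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, for every prime $p$, the mapping class group of a surface of genus
$g\geq 2$ with at least two punctures or boundary components virtually surjects onto a
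Golod--Shafarevich group. It has at least $\exp\exp((\log m)^{\beta})$ subgroups of
index at most $m$, for an explicit $\beta>0$ and all large $m$, whereas the subgroup
growth of $Sp(2g,\Z)$ is quasi-polynomial. The quotient comes from the coinvariants of
the fundamental group of a bordered surface under a finite index subgroup of its
mapping class group. We also prove a partial result towards Serre's goodness, valid in
all positive degrees. A cohomology class of the genus $g+1$ mapping class group, with
coefficients in a finite $\Fp$-module without invariants, vanishes on a finite index
subgroup of the mapping class group of a genus $g$ subsurface. Stable goodness is
reduced to the case of trivial coefficients.
\end{abstract}

\section{Introduction and statements}

Write $\Sigma_{g,s}^n$ for the compact oriented surface of genus $g$ with $s$ boundary
components and $n$ marked points. Its mapping class group $M_{g,s}^n$ is defined using
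homeomorphisms which fix the boundary and the marked points pointwise. Indices $s$ and
$n$ equal to zero are omitted. Funar and Pitsch \cite{FP} showed that the finite
quotients of $M_g$ and of $Sp(2g,\Z)$ are distinguished by their second homology, and
that finite central extensions of $M_g$ are virtually trivial for $g\geq 4$. Two
questions lie behind their work: how rich the profinite completion of a mapping class
group is, and whether it computes the cohomology of the group. We address both by
means of the subgroup which pushes a boundary component around the surface.

Fix a prime $p$. For a group $G$ let $Z_k(G)=\{w\in G: w-1\in I_G^k\}$ be the
Zassenhaus filtration, where $I_G$ is the augmentation ideal of $\Fp[G]$.

\begin{definition}
A finitely generated group is \emph{Golod--Shafarevich} for $p$ if it has the same
pro-$p$ completion as some group
$\langle x_1,\dots,x_d\mid \rho_1,\rho_2,\dots\rangle$, where $\rho_i$ belongs to the
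term $Z_{e_i}$ of the free group and
\[
1-dt+\sum_i t^{e_i}<0\quad\text{for some } t\in(0,1).
\]
\end{definition}

\noindent
The pro-$p$ completion of such a group is infinite and contains a non-abelian free
pro-$p$ group, see \cite[Section 1.1]{Er}. The main result of this article is:

\begin{theorem}\label{GS}
Let $g\geq 2$ and let $p$ be any prime.
\begin{enumerate}
\item There is a finite index subgroup of $M_{g,1}$ such that the largest quotient of
$\pi_1(\Sigma_{g,1})$ on which it acts trivially is Golod--Shafarevich for $p$.
\item If $s+n\geq 2$, then a finite index subgroup of $M_{g,s}^n$ surjects onto a
finitely presented group which is Golod--Shafarevich for $p$.
\end{enumerate}
\end{theorem}

\noindent
In genus $2$ the mapping class groups virtually surject onto non-abelian free groups,
so the interest of (2) lies in genus $g\geq 3$. There, Ivanov's question asks whether
they virtually surject onto $\Z$. We refer to Holden \cite{Ho} for its present state,
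including Fu's example in genus $3$. Putman and Wieland \cite{PW} related this question
to the coinvariants of the rational homology of finite covers of the surface. Part (1)
shows that the coinvariants of the fundamental group itself can be very large, in every
genus $g\geq 2$. Many infinite quotients of mapping class groups were constructed in
\cite{DGO}, but that method gives no control on their finite quotients.

The proof is quantitative. Let $\sigma_m(G)$ be the number of subgroups of index at
most $m$ in $G$, and set
\[
\lambda=g+\sqrt{g^2-1},\qquad \beta_g=1-\frac{\log\lambda}{\log (2g)}>0 .
\]

\begin{theorem}\label{growth}
Let $g\geq 2$, $s+n\geq 2$, $0<\beta<\beta_g$ and let $p$ be any prime. For all
sufficiently large $m$, the group $M_{g,s}^n$ has a normal subgroup $\Lambda$ of index
at most $m$ with
\[
\dim H_1(\Lambda;\Fp)\geq \exp\big((\log m)^{\beta}\big),
\]
and moreover
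\[
\sigma_m(M_{g,s}^n)\geq \exp\exp\big((\log m)^{\beta}\big).
\]
\end{theorem}

\noindent
Thus the subgroup growth is faster than $m^{(\log m)^c}$ for every $c$. By comparison,
Lubotzky \cite{Lu} proved that $\sigma_m(Sp(2g,\Z))\leq m^{C\log m/\log\log m}$. The
quotients of Lie type found in \cite{Fun,MR} and the graded quotients of the Johnson
filtration lead to quasi-polynomial lower bounds. We know of no earlier bound beyond
this range in genus $g\geq 3$. In the other direction, $\dim H_1(\Lambda;\Fp)$ is
sublinear in the index along Farber sequences, by \cite[Thm. D]{ABFG}.

\begin{remark}
Our proof of Theorems \ref{GS} (2) and \ref{growth} does not cover $s+n\leq 1$, and in
particular it says nothing about closed surfaces.
\end{remark}

We turn to cohomology. For a finite abelian group $A$ put
\[
\hH^i(G;A)=\varinjlim H^i(G';A),
\]
the limit being taken over the finite index subgroups $G'\subseteq G$, acting trivially
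on $A$. This is a contravariant functor of $G$. In particular $f\in G$ acts on it by
$c_f^*$, where $c_f(h)=f^{-1}hf$. The group $G$ is \emph{good} in the sense of Serre
\cite[I.2.6]{Se} exactly when these groups vanish for all $i>0$ and all $A$. Goodness of
mapping class groups is an open problem in genus at least $3$.

\begin{theorem}\label{trivial}
Let $g\geq 1$, let $G$ be $M_{g+1,1}$ or $M_{g+1}$, and let $j:M_{g,1}\to G$ be induced
by the inclusion of a subsurface. Then, for every $f\in G$, every $i$ and every finite
abelian group $A$,
\[
j^*\circ c_f^*=j^*:\ \hH^i(G;A)\longrightarrow \hH^i(M_{g,1};A).
\]
\end{theorem}

\noindent
The result of \cite{FP} concerns trivial modules in degree $2$. At the cost of one
handle, we can now treat all non-trivial simple modules in all degrees:

\begin{corollary}\label{modules}
Let $G$ and $j$ be as above and let $A$ be a finite $G$-module.
\begin{enumerate}
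\item If $pA=0$ and $A^G=0$, then every class in $H^i(G;A)$, $i>0$, vanishes on a finite
index subgroup of $M_{g,1}$.
\item Let $E$ be the pull-back to $M_{g,1}$ of an extension of $G$ by $A$. Then the
intersection of the finite index subgroups of $E$ is contained in $A^G$.
\end{enumerate}
\end{corollary}

\noindent
In \cite[Section 4.4.3]{FP} it is asked when Serre's property $A_2$ for trivial modules
implies the same property for all modules. For mapping class groups there is a stable
answer in every degree. Let $H_i(\widehat G;\Fp)$ denote the Pontryagin dual of the
continuous cohomology of the profinite completion of $G$.

\begin{corollary}\label{stable}
For each $N\geq 1$ the following conditions are equivalent.
\begin{enumerate}
\item For every $g$ there is $h\geq g$ such that the restriction
$\hH^i(M_{h,1};\Fp)\to \hH^i(M_{g,1};\Fp)$ is zero for $1\leq i\leq N$.
\item The map
$\varinjlim_g H_i(M_{g,1};\Fp)\to\varinjlim_g H_i(\widehat{M_{g,1}};\Fp)$
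is bijective for $i\leq N$ and surjective for $i=N+1$.
\end{enumerate}
\end{corollary}

\begin{remark}
These results do not settle goodness, even stably. Property $A_2$ for trivial modules,
as stated in \cite[Thm. 1.9]{FP}, includes the injectivity of
$H^3(\widehat{M_g};\Fp)\to H^3(M_g;\Fp)$, which is the kind of input required by
Corollary \ref{stable} for $N=2$. What the argument there establishes is virtual
vanishing in degree $2$ for trivial modules. Serre's passage from virtual vanishing to
injectivity in the next degree requires coinduced modules as well, so we do not use
that part of the statement.
\end{remark}

The article is organized as follows. In Section \ref{secGS} we show that the graded
quotients of the mod $p$ Johnson filtration of $M_{g,1}$ grow at most like $\lambda^k$,
while those of the free group on which it acts grow like $(2g)^k/k$. This gap gives
Theorem \ref{GS}. Section \ref{secgrowth} derives Theorem \ref{growth} from the same
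estimate. Section \ref{seccoh} is independent of the other two and contains the proofs
of Theorem \ref{trivial} and its corollaries. Dimensions and tensor products are over
$\Fp$. For standard facts on mapping class groups we refer to \cite{FM}.

\section{Proof of Theorem \ref{GS}}\label{secGS}

\subsection{Preliminaries}

We use two classical theorems of Jennings and Lazard, see \cite[Ch. 11--12]{DDMS}.
First, for any group $G$ with lower central series $\gamma_i(G)$,
\begin{equation}\label{lazard}
Z_k(G)=\prod_{ip^e\geq k}\gamma_i(G)^{p^e}.
\end{equation}
In particular a surjection of groups maps $Z_k$ onto $Z_k$. Second, for a finite
$p$-group $G$,
\begin{equation}\label{jennings}
h_G(t):=\sum_{k\geq 0}\dim (I_G^k/I_G^{k+1})\,t^k
=\prod_{k\geq 1}\big(1+t^k+\dots+t^{(p-1)k}\big)^{\dim Z_k(G)/Z_{k+1}(G)} .
\end{equation}

Let $g\geq 2$ and $d=2g$. The group $F=\pi_1(\Sigma_{g,1})$, based on the boundary, is
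free on $\mathcal X=\{x_1,y_1,\dots,x_g,y_g\}$. The boundary is
$\zeta=\prod_i[x_i,y_i]$, and $\pi=F/\langle\!\langle\zeta\rangle\!\rangle$ is the
fundamental group of $\Sigma_g$. We view $\Gamma=M_{g,1}$ as a group of automorphisms of
$F$ fixing $\zeta$.

Put $I=I_F$. The graded algebra $\TT=\bigoplus I^k/I^{k+1}$ is the tensor algebra of
$H=I/I^2$. The classes $X_i,Y_i$ of $x_i-1,y_i-1$ form a basis of $H$, and the class of
$\zeta-1$ in $\TT_2$ is
\[
\omega=\sum_{i=1}^g(X_iY_i-Y_iX_i).
\]
The mod $p$ Johnson filtration (see e.g. \cite{HM}) consists of the finite index normal
subgroups
\[
\Gamma_k=\{f\in\Gamma:(f-1)I\subseteq I^{k+1}\},\qquad k\geq 1 .
\]
If $f\in\Gamma_k$, then $f(w)w^{-1}\in Z_{k+1}(F)$ for all $w\in F$. Moreover $f-1$ maps
$I^l$ into $I^{l+k}$ and induces a derivation $\tau_k(f)$ of $\TT$ of degree $k$. This
derivation kills $\omega$, because $f$ fixes $\zeta$. The map $\tau_k$ is a homomorphism
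with kernel $\Gamma_{k+1}$. The operator identities
$[f,f']-1=(ff'-f'f)f^{-1}f'^{-1}$ and $f^p-1=(f-1)^p$ give
\[
[\Gamma_k,\Gamma_l]\subseteq\Gamma_{k+l},\qquad
\tau_{k+l}([f,f'])=[\tau_k(f),\tau_l(f')],\qquad
\Gamma_k^p\subseteq\Gamma_{pk}.
\]
Hence $Z_k(\Gamma_1)\subseteq\Gamma_k$, by (\ref{lazard}).

\subsection{Reduction to a growth estimate}\label{reduction}

Everything rests on the following bound, which is proved in Section \ref{proofthin}.

\begin{proposition}\label{thin}
For all $k\geq 1$ we have $\dim\Gamma_k/\Gamma_{k+1}\leq 2d\lambda^{k+1}+d+1$.
\end{proposition}

\noindent
The reason is that the filtration is almost entirely detected on the closed surface
group $\pi$. For the lower central series, injectivity theorems of this kind are due to
Ihara and Kaneko \cite{IK} and Takao \cite{Ta}; see also Morita's survey \cite{Mo}. We
need a mod $p$ version and will prove it directly. The use of a summable family of deep
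relations goes back to Golod \cite{Go}. A recent application of the Golod--Shafarevich
inequality to covers of curves over an arithmetic base appears in \cite{KP}.

\begin{proof}[Proof of Theorem \ref{GS}]
Write $\iota_w$ for conjugation by $w\in F$. If $\iota_w\in\Gamma$, then $w$ commutes
with $\zeta$. Therefore $\{w\in F:\iota_w\in\Gamma_k\}$ is cyclic; let $z_k$ be a
generator. We have $z_k\in Z_k(F)$. Otherwise the leading term of $z_k-1$ would have
degree between $1$ and $k-1$ and would commute with $H$, whereas the center of $\TT$ is
$\Fp$. Define
\[
B_k=F/\langle\!\langle\, z_k,\ f(w)w^{-1}\ (f\in\Gamma_k,\ w\in F)\,\rangle\!\rangle .
\]
For any homomorphism $\varphi$ defined on $F$, the elements $f\in\Gamma$ with
$\varphi\circ f=\varphi$ form a subgroup. It is thus enough to let $w$ run over
$\mathcal X$ and $f$ over a finite generating set of $\Gamma_k$. So $B_k$ is finitely
presented.

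For each $l$ choose a subset $S_l\subset\Gamma_l$ lifting a basis of
$\Gamma_l/\Gamma_{l+1}$, and put
\[
B'_k=\langle\,\mathcal X\mid z_k,\ f(x)x^{-1}\ (x\in\mathcal X,\ f\in S_l,\ l\geq k)\,\rangle .
\]
The surjection $B'_k\to B_k$ induces an isomorphism of pro-$p$ completions. Indeed, let
$\varphi$ be a homomorphism from $F$ to a finite $p$-group which factors through $B'_k$.
Then $\varphi\circ f=\varphi$ for all $f\in S_l$ with $l\geq k$. The same holds for all
$f\in\Gamma_L$, if $L\geq k$ is so large that $\varphi$ kills $Z_{L+1}(F)$. These
elements generate $\Gamma_k$, so $\varphi$ factors through $B_k$.

Since $\lambda<d$, we can fix $t$ with
\begin{equation}\label{choice}
1/d<t<1/\lambda .
\end{equation}
The series attached to the relators of $B'_k$ is
\[
r_k(t)=t^k+d\sum_{l\geq k}|S_l|\,t^{l+1}.
\]
By Proposition \ref{thin} it converges, and it tends to $0$ as $k\to\infty$. Thus, with
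$\varepsilon=(dt-1)/2>0$,
\begin{equation}\label{slack}
dt-1-r_k(t)\geq\varepsilon\qquad\text{for all large }k .
\end{equation}
For these $k$ the group $B_k$ is Golod--Shafarevich. The same argument without the
relator $z_k$ proves (1).

For (2), capping boundary components by marked discs and forgetting marked points gives
a surjection $M_{g,s}^n\to M_g^2$. Identify $\Sigma_{g,1}$ with the complement of an
open disc centered at the first marked point, the second one being the base point on
$\partial\Sigma_{g,1}$. Then $M_g^2$ acts on $F$. By the Birman exact sequence, the
kernel of the map $M_g^2\to M_g^1$ which forgets the second point acts as $\iota(F)$.
Since $\Gamma$ surjects onto $M_g^1$, the image of $M_g^2$ in $\mathrm{Aut}(F)$ is
\[
\mathcal A=\iota(F)\,\Gamma .
\]
The subgroup $\mathcal A_k=\iota(F)\,\Gamma_k$ has finite index in $\mathcal A$. Define
\[
\theta_k:\mathcal A_k\to B_k,\qquad \theta_k(\iota_wf)=w\qquad(w\in F,\ f\in\Gamma_k).
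\]
If $\iota_wf=\iota_{w'}f'$, then $w'^{-1}w$ is a power of $z_k$, so $\theta_k$ is well
defined. It is a homomorphism because $\iota_wf\,\iota_{w'}f'=\iota_{wf(w')}ff'$ and
$f(w')=w'$ in $B_k$. It is clearly surjective.
\end{proof}

\subsection{The algebra of the closed surface}

Let $J\subset\TT$ be the two-sided ideal generated by $\omega$ and let $\UU=\TT/J$.

\begin{lemma}\label{algebra}
The following hold.
\begin{enumerate}
\item $\dim\UU_k\leq 2\lambda^k$.
\item The map $u_0\otimes\dots\otimes u_r\mapsto u_0\,\omega\,u_1\cdots\omega\,u_r$ is an
isomorphism $\UU^{\otimes(r+1)}\to J^r/J^{r+1}$.
\item Left multiplication by $X_2$ is injective on $\UU$, and the center of $\UU$ is
$\Fp$.
\item If a linear map $e:H\to\UU_k$ satisfies $\sum_i(X_ie(Y_i)-Y_ie(X_i))=0$, then
there is $c\in\UU_{k-1}$ with $e(x)=xc$ for all $x\in H$. Here $\UU_{-1}=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
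Order the words of each length lexicographically, with $X_1$ the largest letter. The
leading word of $\omega$ is $X_1Y_1$. Call a word \emph{reduced} if it does not contain
$X_1Y_1$. Occurrences of $X_1Y_1$ cannot overlap, so each word is the leading word of
exactly one product $u_0\omega u_1\cdots\omega u_r$ with $r\geq 0$ and all $u_i$
reduced. These products therefore form a basis of $\TT$. Expanding each factor $\TT$ of
$\TT\omega\TT\cdots\omega\TT$ in this basis shows that $J^r$ is spanned by the basis
elements with at least $r$ factors $\omega$. This proves (2), and shows that the reduced
words form a basis of $\UU$.

The number $n_k$ of reduced words of length $k$ satisfies $n_{k+1}=dn_k-n_{k-1}$. Hence
$n_k=(\lambda^{k+1}-\lambda^{-k-1})/(\lambda-\lambda^{-1})$, which gives (1).

Multiplication by $X_2$ or $Y_2$ on either side preserves reduced words. This gives the
first claim of (3). It also shows that a combination of reduced words which is central
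in $\UU$ commutes with $X_2$ and $Y_2$ in $\TT$, and hence is a scalar.

For (4), lift $e$ to $\tilde e:H\to\TT_k$. As $J=\omega\TT+HJ$, we can write
\[
\sum_i\big(X_i\tilde e(Y_i)-Y_i\tilde e(X_i)\big)\in\omega c+HJ
\]
with $c\in\TT_{k-1}$. Comparing the terms which begin with a given letter, we find
$\tilde e(Y_i)\equiv Y_ic$ and $\tilde e(X_i)\equiv X_ic$ modulo $J$.
\end{proof}

Let $\langle\,,\rangle$ be the symplectic form on $H$ for which $X_i,Y_i$ is a
symplectic basis. For $a\in H$ let $\delta_a$ be the derivation of $\TT$ given by
$\delta_a(x)=\langle a,x\rangle\,\omega$ for $x\in H$. Checking on basis vectors $a$
gives $\delta_a(\omega)=[a,\omega]$. Thus the derivation
\[
P_a=\ad_a-\delta_a
\]
kills $\omega$ and induces $\ad_a$ on $\UU$.

\begin{lemma}\label{centralizer}
Let $D$ be a non-zero derivation of $\TT$ of degree $k$ such that $D(\omega)=0$,
$D(H)\subseteq J$ and $[D,P_a]=0$ for all $a\in H$. Then $k$ is even and $D$ is a scalar
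multiple of $\ad_{\omega^{k/2}}$.
\end{lemma}

\noindent
We first explain how this lemma is used, and prove it in Section \ref{proofcent}.

\subsection{Proof of Proposition \ref{thin}}\label{proofthin}

Let $\Pi=\ker(M_{g,1}\to M_g)$ be the disc pushing subgroup and $T_\partial$ the Dehn
twist along the boundary. There is a central extension
\[
1\to\langle T_\partial\rangle\to\Pi\to\pi\to 1 ,
\]
in which an element lying over $u\in\pi$ acts on $\pi$ as conjugation by $u$, see
\cite[Section 4.2]{FM}. The projection is $\Gamma$-equivariant, and
$\Pi\subseteq\Gamma_1$ because $\Pi$ acts trivially on homology.

For $x\in\mathcal X$ choose $\alpha_x\in\Pi$ lying over $x$, and let $a\in H$ be the
class of $x-1$. We claim that
\[
\tau_1(\alpha_x)=P_a .
\]
Indeed, $\alpha_x(w)$ and $xwx^{-1}$ differ by an element of the normal closure of
$\zeta$. Hence $\tau_1(\alpha_x)-\ad_a$ maps $H$ into $\Fp\omega$, so that
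$\tau_1(\alpha_x)=\ad_a-\delta_{a'}$ for some $a'\in H$. This derivation kills $\omega$,
which gives $[a-a',\omega]=0$. The centralizer in $\TT$ of a non-zero vector of $H$
consists of the polynomials in that vector, so $a=a'$.

Let $V\subseteq\tau_k(\Gamma_k)$ be the subspace of derivations which map $H$ into $J$.
The quotient $\tau_k(\Gamma_k)/V$ embeds in $\mathrm{Hom}(H,\UU_{k+1})$, whose dimension
is at most $2d\lambda^{k+1}$. It remains to prove that $\dim V\leq d+1$.

Let $f\in\Gamma_k$ with $\tau_k(f)\in V$, and let $x\in\mathcal X$. The class of
$f(x)-x$ in $\TT_{k+1}$ lies in $J$. Therefore $f(x)-x$ is congruent modulo $I^{k+2}$ to
an element of the ideal generated by $\zeta-1$. It follows that the image of
$f(x)x^{-1}$ in $\pi$ belongs to $Z_{k+2}(\pi)$. The commutator
$[f,\alpha_x]=f\alpha_xf^{-1}\alpha_x^{-1}\in\Pi$ lies over this element. By
(\ref{lazard}),
\[
[f,\alpha_x]\in Z_{k+2}(\Pi)\,\langle T_\partial\rangle
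\subseteq\Gamma_{k+2}\,\langle T_\partial\rangle .
\]
Since $[f,\alpha_x]\in\Gamma_{k+1}$, we conclude that
\[
[\tau_k(f),P_a]=\tau_{k+1}([f,\alpha_x])\in
L:=\tau_{k+1}\big(\langle T_\partial\rangle\cap\Gamma_{k+1}\big).
\]
The space $L$ is the image of a cyclic group, so $\dim L\leq 1$. Letting $a$ run over
our basis of $H$ we obtain a linear map $V\to L^d$. By Lemma \ref{centralizer} its
kernel has dimension at most $1$. Thus $\dim V\leq d+1$. \qed

\subsection{Proof of Lemma \ref{centralizer}}\label{proofcent}

Let $r\geq 1$ be maximal with $D(H)\subseteq J^r$, and put
$W=J^r/J^{r+1}=\UU^{\otimes(r+1)}$. This is a $\UU$-bimodule, in which left
multiplication acts on the first factor and right multiplication on the last one. It is
graded by the multidegrees $\mathbf n=(n_0,\dots,n_r)$, which we order
lexicographically. Let $\mathbf e_0,\dots,\mathbf e_r$ be the unit vectors. We will use
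repeatedly that
\begin{equation}\label{lex}
\mathbf n+\mathbf e_0-\mathbf e_i>\mathbf n\qquad\text{for }i\geq 1 .
\end{equation}

\medskip\noindent
\emph{Step 1. The non-zero map $E:H\to W$ induced by $D$ has the form $E(x)=xm-mx$, for
some $m\in W$.}

The equation $D(\omega)=0$ gives
\begin{equation}\label{cocycle}
\sum_i\big([E(X_i),Y_i]+[X_i,E(Y_i)]\big)=0 .
\end{equation}
Let $\mathbf n$ be the largest multidegree occurring in $E(H)$, and $E_{\mathbf n}$ the
corresponding component of $E$. By (\ref{lex}), right multiplications do not contribute
to the component of (\ref{cocycle}) of multidegree $\mathbf n+\mathbf e_0$. That
component reads
\[
\sum_i\big(X_iE_{\mathbf n}(Y_i)-Y_iE_{\mathbf n}(X_i)\big)=0 .
\]
Lemma \ref{algebra} (4), applied in the first tensor factor, gives
$E_{\mathbf n}(x)=xc$ with $c\in W$ of multidegree $\mathbf n-\mathbf e_0$. The map
$x\mapsto xc-cx$ satisfies (\ref{cocycle}), since $\omega$ acts as zero on $W$.
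Subtracting it from $E$ lowers the largest multidegree, because $cx$ has multidegree
$\mathbf n-\mathbf e_0+\mathbf e_r<\mathbf n$. There are finitely many multidegrees of a
given total degree, so the process terminates. We obtain a non-zero $m$, which we lift
to an element $\tilde m\in J^r$ of degree $k$.

\medskip\noindent
\emph{Step 2. We have $P_a(m)=0$ in $W$ for all $a\in H$.}

The derivation $D'=D+\ad_{\tilde m}$ maps $H$, and hence all of $\TT$, into $J^{r+1}$.
Since $P_a(\omega)=0$, the derivation $P_a$ preserves every power of $J$. So
$[P_a,D']=\ad_{P_a(\tilde m)}$ also maps $\TT$ into $J^{r+1}$. This means that
$m'=P_a(m)\in W$ satisfies $X_2m'=m'X_2$. If $m'$ were non-zero, its component
$m'_{\mathbf n}$ of largest multidegree would satisfy $X_2m'_{\mathbf n}=0$, by
(\ref{lex}). This contradicts Lemma \ref{algebra} (3).

\medskip\noindent
\emph{Step 3. The element $m$ is a scalar multiple of $1\otimes\dots\otimes 1$.}

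On $W$ the derivation $P_a$ is the sum of the operators $\ad_a$ acting on each of the
$r+1$ factors. Let $m_{\mathbf n}$ be the component of $m$ of largest multidegree. By
Step 2 and (\ref{lex}), it is killed by $\ad_a$ acting on the first factor, for all $a$.
The center of $\UU$ is $\Fp$, so $n_0=0$. As $\mathbf n$ is the largest multidegree, it
follows that $m=1\otimes m_1$, where $m_1\in\UU^{\otimes r}$ is killed by the sum of the
operators $\ad_a$ on its $r$ factors. Repeating the argument proves the claim.

\medskip
Consequently $k=2r$ and $\tilde m$ is a multiple of $\omega^r$. Finally, $D'(H)$ lies in
the part of $J^{r+1}$ of degree $2r+1$, which is zero. Hence $D=-\ad_{\tilde m}$. \qed

\section{Homology growth and the proof of Theorem \ref{growth}}\label{secgrowth}

\subsection{A Golod--Shafarevich inequality for subgroups}

The subgroup growth of general Golod--Shafarevich groups was bounded from below by
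Jaikin-Zapirain \cite[Appendix B]{Er}. The next lemma is a homological form of the
weighted Schreier estimates of that paper. We include its short proof. Applying it to
all the groups $B'_k$ will give a bound for every large $m$.

\begin{lemma}\label{schreier}
Let $B=\langle x_1,\dots,x_d\mid\rho_1,\rho_2,\dots\rangle$, where $\rho_i$ lies in the
term $Z_{e_i}$ of the free group. Let $0<t<1$ and assume that $r(t)=\sum_it^{e_i}$ is
finite. If $N$ is a normal subgroup of $B$ and $G=B/N$ is a finite $p$-group, then
\[
\dim H_1(N;\Fp)\geq 1+\big(dt-1-r(t)\big)\,h_G(t).
\]
\end{lemma}

\begin{proof}
The space of $1$-chains of the $G$-cover of the presentation complex is $C=\Fp[G]^d$,
with boundary map $\partial(c_1,\dots,c_d)=\sum c_l(x_l-1)$. Thus $H_1(N;\Fp)=K/R$,
where $K=\ker\partial$ and $R$ is the sum of the submodules $R_i$ generated by the
vectors of Fox derivatives of the $\rho_i$.

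Filter $C$ by $C_l=(I_G^{l-1})^d$, $l\geq 1$. This filtration is finite, since $I_G$ is
nilpotent. For a subspace $V\subseteq C$ put
\[
w(V)=\sum_{l\geq 1}t^l\dim\frac{V\cap C_l}{V\cap C_{l+1}}
=(1-t)\sum_{l\geq 1}t^l\dim\frac{V+C_{l+1}}{C_{l+1}} .
\]
The first expression shows that $\dim K/R\geq w(K)-w(R)$. The second one shows that
$w(V+V')\leq w(V)+w(V')$.

We have $w(C)=dt\,h_G(t)$. The map $\partial$ sends $C_l$ onto $I_G^l$ for every $l$, so
\[
w(K)=dt\,h_G(t)-\big(h_G(t)-1\big).
\]
The generator of $R_i$ lies in $C_{e_i}$. Hence the image of $R_i$ in $C/C_{l+1}$ is
zero for $l<e_i$, and is a quotient of $\Fp[G]/I_G^{l+1-e_i}$ for $l\geq e_i$. This gives
$w(R_i)\leq t^{e_i}h_G(t)$. As $R$ is the sum of finitely many of the $R_i$, we get
$w(R)\leq r(t)h_G(t)$, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{growth}}

We keep the notation of Section \ref{reduction}. Since $M_{g,s}^n$ surjects onto
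$\mathcal A$, it is enough to prove both estimates for $\mathcal A$. As
$\beta<\beta_g$, we can choose $t$ in (\ref{choice}) so close to $1/\lambda$ that
\[
\beta':=\frac{\log(dt)}{\log d}>\beta .
\]

Consider the subgroup
\[
\Lambda_k=\iota(Z_k(F))\,\Gamma_k .
\]
It is normal in $\mathcal A$. Indeed, $\iota(Z_k(F))$ is normal, $\Gamma$ normalizes
$\Gamma_k$, and $\iota_wf\iota_w^{-1}=\iota_{wf(w)^{-1}}f\in\Lambda_k$ for
$f\in\Gamma_k$. The space $Z_l(F)/Z_{l+1}(F)$ embeds in $\TT_l$ and contains the degree
$l$ part of the free Lie algebra on $H$. Its dimension is therefore at most $d^l$ and,
by Witt's formula, at least $d^l/(2l)$ for large $l$. Together with Proposition
\ref{thin}, the upper bound gives a constant $c=c(g,p)$ such that
\begin{equation}\label{index}
[\mathcal A:\Lambda_k]\leq[F:Z_k(F)]\,[\Gamma:\Gamma_k]\leq\exp(c\,d^k).
\end{equation}

All relators of $B_k$ lie in $Z_k(F)$, so $G_k=F/Z_k(F)$ is a quotient of $B_k$ and of
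$B'_k$. Let $N_k$ and $N'_k$ be the two kernels. Then $\theta_k$ maps $\Lambda_k$ onto
$N_k$. Moreover $H_1(N_k;\Fp)\cong H_1(N'_k;\Fp)$, because $B_k$ and $B'_k$ have the
same pro-$p$ completion and $G_k$ is a finite $p$-group. For large $k$, Lemma
\ref{schreier}, (\ref{slack}) and (\ref{jennings}) now give
\begin{equation}\label{betti}
\dim H_1(\Lambda_k;\Fp)\geq\varepsilon\,h_{G_k}(t)
\geq\varepsilon\,(1+t^{k-1})^{d^{k-1}/(2k)}
\geq\varepsilon\exp\left(\frac{(dt)^{k-1}}{4k}\right).
\end{equation}

Given a large $m$, let $k$ be maximal with $p\exp(c\,d^k)\leq m$. Then $d^k$ is
comparable to $\log m$, and $(dt)^k=(d^k)^{\beta'}$. By (\ref{index}) the index of
$\Lambda_k$ is at most $m/p$. By (\ref{betti}) the number $b=\dim H_1(\Lambda_k;\Fp)$
satisfies
\[
\log b\geq c'\,\frac{(\log m)^{\beta'}}{\log\log m}\geq 2(\log m)^{\beta}
\]
for some $c'>0$ and all large $m$. This proves the first assertion. The group
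$\Lambda_k$ has at least $p^{b-1}$ subgroups of index $p$, all of which have index at
most $m$ in $\mathcal A$. This proves the second one. \qed

\section{Virtual cohomology of mapping class groups}\label{seccoh}

\subsection{Proof of Theorem \ref{trivial}}

Pushing the foot of a handle was used by Putman and Wieland \cite{PW} to compare the
first homology in genus $g$ and $g+1$. Here it acts in all degrees, because the pushing
subgroup is good. We omit the coefficients $A$ from the notation.

\begin{lemma}\label{split}
Let $G'=N\rtimes Q$, where $N$ is the product of $\Z$ and a finitely generated free
group, and let $j':Q\to G'$ be the inclusion. Then $j'^*\circ c_\nu^*=j'^*$ on
$\hH^*(G')$ for all $\nu\in N$.
\end{lemma}

\begin{proof}
The subgroups $N_0\rtimes Q_0$, with $N_0$ characteristic of finite index in $N$ and
$Q_0$ of finite index in $Q$, are cofinal among the finite index subgroups of $G'$. Take
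the direct limit of their Hochschild--Serre spectral sequences. The group $N$ is good
\cite[I.2.6]{Se} and the groups $H^q(N_0)$ are finite. So for $q>0$ the restriction from
$H^q(N_0)$ to a sufficiently small finite index subgroup is zero. Only the bottom row
survives in the limit, and the projection $\mathrm{pr}:G'\to Q$ induces an isomorphism
$\hH^*(Q)\to\hH^*(G')$. The lemma now follows from
$\mathrm{pr}\circ c_\nu\circ j'=\mathrm{pr}\circ j'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{trivial}]
As $M_{g+1,1}$ surjects onto $M_{g+1}$, we may assume that $G=M_{g+1,1}$. The set
\[
\mathcal S=\{f\in G: j^*\circ c_f^*=j^*\}
\]
is a subgroup of $G$. It contains the centralizer of $j(M_{g,1})$. It is normalized by
$j(M_{g,1})$, because $j^*$ is equivariant. We have to show that $\mathcal S=G$.

The group $G$ is generated by the Dehn twists along the Lickorish curves
\cite[Section 4.4]{FM}. These are a meridian $\mu_l$ and a longitude $\ell_l$ in each
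handle, $1\leq l\leq g+1$, and the band sums $\gamma_l$ of $\mu_l$ and $\mu_{l+1}$,
$1\leq l\leq g$. We choose them so that all lie in $\Sigma_{g,1}$, except for
\[
\mu=\mu_{g+1},\qquad \ell=\ell_{g+1},\qquad \gamma=\gamma_g .
\]
The curves $\mu$ and $\ell$ are disjoint from $\Sigma_{g,1}$, so
$T_\mu,T_\ell\in\mathcal S$. The arc defining the band sum $\gamma$ crosses
$\partial\Sigma_{g,1}$ once. The curve $\gamma$ meets $\ell$ once and is disjoint from
$\mu_g$.

Let $\Sigma'$ be a regular neighborhood of the union of $\Sigma_{g,1}$, this arc and
$\mu$. It has genus $g$ and two boundary components, one of which is parallel to $\mu$.
Capping that component with a disc gives a retraction of the mapping class group of
$\Sigma'$ onto $M_{g,1}$. Its kernel $N$ is the fundamental group of the unit tangent
bundle of $\Sigma_{g,1}$, which is the product of $\Z$ and a free group of rank $2g$. By
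Lemma \ref{split} the image of $N$ in $G$ lies in $\mathcal S$. The curves $\gamma$ and
$\mu_g$ become isotopic after capping, so
\[
\nu=T_{\mu_g}T_\gamma^{-1}\in\mathcal S .
\]
The twist $T_{\mu_g}$ commutes with $T_\ell$ and $T_\gamma$. Using the braid relation we
obtain
\[
\nu\,T_\ell\,\nu^{-1}=T_\gamma^{-1}T_\ell T_\gamma=T_\ell T_\gamma T_\ell^{-1}.
\]
Hence $T_\gamma\in\mathcal S$, and then $T_{\mu_g}\in\mathcal S$. The remaining
generators are twists along non-separating curves of $\Sigma_{g,1}$, so they are
conjugate to $T_{\mu_g}$ under $j(M_{g,1})$. Thus $\mathcal S=G$.
\end{proof}

\subsection{Proof of Corollary \ref{modules}}

Let $x\in H^i(G;A)$. Restricting $x$ to the kernel of the action on $A$ gives a class
$\hat x\in\hH^i(G;A)$, where $A$ is now viewed as an abelian group. For $f\in G$ let
$f_*$ be the map induced by the automorphism $f$ of the coefficients. Inner
automorphisms act trivially on $H^i(G;A)$, which means that $f_*c_f^*\hat x=\hat x$. Put
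$y=j^*\hat x$. By Theorem \ref{trivial},
\begin{equation}\label{invariant}
f_*y=y\qquad\text{for all }f\in G .
\end{equation}

If $pA=0$, then $\hH^i(M_{g,1};A)=\hH^i(M_{g,1};\Fp)\otimes A$. Equation
(\ref{invariant}) says that $y$ lies in $\hH^i(M_{g,1};\Fp)\otimes A^G$. This proves
(1).

For (2), let $x\in H^2(G;A)$ be the class of the extension. Since $\hH^1$ always
vanishes, the functor $\hH^2(M_{g,1};-)$ preserves injections. If $f_1,\dots,f_e$
generate $G$, the map $a\mapsto(f_la-a)_l$ embeds $A/A^G$ into $A^e$. By
(\ref{invariant}), the image of $y$ in $\hH^2(M_{g,1};A/A^G)$ is therefore zero. So
$E/A^G$ splits over a finite index subgroup of $M_{g,1}$. The latter group is residually
finite, being a group of automorphisms of a finitely generated free group. Hence
$E/A^G$ is residually finite. \qed

\subsection{Proof of Corollary \ref{stable}}

All coefficients are $\Fp$. The direct limit of the Hochschild--Serre spectral sequences
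of the finite index normal subgroups of $M_{g,1}$ is a spectral sequence
\[
H^i\big(\widehat{M_{g,1}};\hH^q(M_{g,1})\big)\Longrightarrow H^{i+q}(M_{g,1}),
\]
natural in $g$. Take Pontryagin duals, and then the direct limit over $g$. We obtain a
homological spectral sequence converging to $\mathcal H_*=\varinjlim H_*(M_{g,1})$, with
bottom row $\widehat{\mathcal H}_*=\varinjlim H_*(\widehat{M_{g,1}})$. Put
$\mathcal Z_q=\varinjlim\hH^q(M_{g,1})^\vee$.

We claim that $\mathcal Z_q=0$ if and only if for each $g$ the restriction
$\hH^q(M_{h,1})\to\hH^q(M_{g,1})$ is zero for large $h$. One direction is clear.
Conversely, if $\mathcal Z_q=0$, the compact group $\hH^q(M_{g,1})^\vee$ is the
increasing union of the closed kernels of the transition maps. By Baire's theorem one of
these kernels is open, hence of finite index, so some kernel is the whole group. This
proves the claim. It follows that condition (1) is equivalent to
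$\mathcal Z_1=\dots=\mathcal Z_N=0$, and that row $q$ of the limit spectral sequence
vanishes whenever $\mathcal Z_q=0$.

By Theorem \ref{trivial}, the image of $\hH^q(M_{g+1,1})$ in $\hH^q(M_{g,1})$ consists
of $M_{g,1}$-invariant classes. Hence the term $E^2_{0,q}$ of the limit spectral
sequence is $\mathcal Z_q$ itself. If $q\geq 1$ and
$\mathcal Z_1=\dots=\mathcal Z_{q-1}=0$, we thus have an exact sequence
\[
\mathcal H_{q+1}\to\widehat{\mathcal H}_{q+1}\to\mathcal Z_q\to
\mathcal H_q\to\widehat{\mathcal H}_q\to 0 .
\]
The equivalence of (1) and (2) follows by induction on $q\leq N$. \qed

\end{document}
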